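# Boundedness of semistable sheaves on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Maruyama's boundedness theorem for compact Kähler manifolds of any dimension. We also show that Uhlenbeck limits of Hermitian–Einstein metrics are limits in finite-dimensional flat families of torsion-free sheaves. Consequently, moduli spaces of slope-stable sheaves are compact when there are no strictly semistable sheaves. The main tool is a Riemann–Hilbert factorization in two variables transverse to the bubbling locus.

## 1. Introduction

Throughout, $X$ is a compact connected complex manifold of dimension $n\ge2$, and stability means slope stability. A set of coherent sheaves on $X$ is *bounded* if its members are isomorphic to fibres $\mathcal F_z$ of one coherent sheaf $\mathcal F$ on $X\times S$, with $z$ in a compact subset of the complex space $S$ [T1, T2].

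Teleman's paper [Te] grew out of a project with Toma on boundedness in non-algebraic geometry. It opens with the problem of relating convergence of Hermitian–Einstein connections to convergence of sheaves in the sense of deformation theory. The best previous results are these.

* For projective $X$, boundedness of semistable sheaves is Maruyama's theorem [Mar]; see [GT] for Kähler polarizations. Uhlenbeck limits were compared with algebraic limits by Li [Li] and Greb–Sibley–Toma–Wentworth [GSTW].
* For compact Kähler $X$, Toma [T1] proved a boundedness criterion for quotients of sheaves already known to be bounded. This covers rank one.
* For compact Kähler *surfaces*, Zhou [Z] recently proved boundedness and realized Uhlenbeck limits as flat limits, using bubble trees and Hörmander estimates.

To my knowledge, both problems were open for non-projective manifolds of dimension at least three. We solve them in all dimensions.

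**Theorem A.** *Let $\mathcal K$ be a compact set of Kähler classes on $X$, and fix $r$ and $C$.*

1. *The set of reflexive sheaves $E$ of rank $r$ which satisfy, for some $\omega\in\mathcal K$,*
$$\mu_{\max,\omega}(E)\le C,\qquad c_1(E)\,\omega^{n-1}\ge -C,\qquad \mathrm{ch}_2(E)\,\omega^{n-2}\ge -C$$
*is bounded.*
2. *The set of torsion-free sheaves with a given Chern character which satisfy $\mu_{\max,\omega}\le C$ for some $\omega\in\mathcal K$ is bounded. In particular, semistable sheaves with given rank and Chern classes form a bounded set.*

A Hermitian–Einstein metric on a reflexive sheaf will mean a smooth one on the locally free locus, with finite *energy* $\int|F|^2$.

**Theorem B.** *Let $(X,\omega)$ be Kähler, and let $E_i$ be a sequence of rank $r$ reflexive sheaves with Hermitian–Einstein metrics of bounded energy. A subsequence has an Uhlenbeck limit $E_\infty$, and for this subsequence there are a complex space germ $(S,0)$, an $S$-flat coherent sheaf $\mathcal F$ on $X\times S$, and points $z_i\to0$ such that*
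$$\mathcal F_{z_i}\cong E_i,\qquad \mathcal F_0\text{ is torsion-free and semistable},\qquad \mathcal F_0^{**}\cong E_\infty .$$

**Theorem C.** *On a compact Kähler manifold, every sequence of stable torsion-free sheaves with fixed Chern character has a subsequence converging in a flat family to a semistable torsion-free sheaf. If all semistable sheaves with this Chern character are stable, their moduli space is compact.*

These follow from Theorem 3.1, which needs neither a Kähler metric nor the Einstein equation. It also applies to non-Kähler manifolds (Remark 7.3). We do not compare bubbling multiplicities, nor construct a complex structure on the Uhlenbeck compactification.

**Method.** Transition functions away from the bubbling set forget the position of a bubble, just as $\varepsilon/(x-a)$ forgets $a$ when $\varepsilon\to0$. We therefore enrich them by $2$-forms recording the second Chern class (§3). A Riemann–Hilbert factorization shows that the enriched data on a fixed compact set determine, *holomorphically*, the enriched data on any larger compact set off the bubbling set (§4). A fixed point argument then makes the data finite-dimensional (§5).

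The use of Riemann–Hilbert problems follows the viewpoint of [Te]. The normal form in §4 is suggested by framed bundles as in [Do], and the overall strategy by Douady's and Barlet's constructions [Dou, Ba]. Lemma 2.3 adapts the tau function calculus of Widom and Malgrange [W, Mal]. The group (3.2) is familiar from holomorphic string algebroids [GRT].

### Conventions and known results

We take limits along an ultrafilter on an index set $I$. "Almost all $i$" refers to this ultrafilter. Finite unions of bounded sets are bounded, so **a set of sheaves is bounded if and only if every ultrafilter on it contains a bounded subset**. Statements about sequences follow by taking a free ultrafilter on $\mathbb N$ and extracting a subsequence.

**(F1)** A reflexive sheaf is locally free outside an analytic set of codimension $\ge3$. Near a closed polydisc it is the kernel of a map of free sheaves, so its sections obey the Hartogs extension theorems.

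**(F2)** [Sh] Let $\Sigma$ be closed in an open subset of $\mathbb C^n$, with Hausdorff measure $\mathcal H^{2n-3}(\Sigma)=0$, and let $w$ be a point. Almost every complex line through $w$ misses $\Sigma\setminus\{w\}$. Almost every complex $2$-plane through $w$ meets $\Sigma$ in an $\mathcal H^1$-null set. Holomorphic functions extend across $\Sigma$.

**(F3)** [BS] A Hermitian holomorphic bundle with $L^2$ curvature, defined off a closed set of finite $\mathcal H^{2n-4}$-measure, extends as a reflexive sheaf. If the metric is Hermitian–Einstein, it extends smoothly over the locally free locus. On a compact Kähler manifold a reflexive sheaf has a Hermitian–Einstein metric exactly when it is polystable. For a stable sheaf, the metric of [BS] satisfies
$$\int|F|^2\le -a_n\,\mathrm{ch}_2(E)\,\omega^{n-2}+b_n\,\mathrm{rk}(E)\,\mu_\omega(E)^2/\omega^n ,\tag{1.1}$$
with dimensional constants $a_n,b_n>0$. This is the estimate behind their Bogomolov inequality. It comes from Chern–Weil theory on a resolution and Fatou's lemma.

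**(F4)** If a reflexive sheaf has a smooth metric with $L^2$ curvature on its locally free locus, then $\operatorname{tr}(F\wedge F)$ is a closed current. Indeed, its differential is a flat current of dimension $2n-5$ supported on an $\mathcal H^{2n-5}$-null set, so it vanishes [Fe, 4.1.20].

**(F5)** [T1, §§2–4] Kernels, images, extensions and tensor products formed from bounded sets are bounded. A bounded set has finitely many Chern characters. If $X$ is Kähler, reduced pure-dimensional subspaces of bounded volume form a bounded set. So do quotients, with given Chern character, of members of a bounded set.

**(F6)** (Frisch, Grauert; see [T1, §3]) Let $S$ be reduced and $\mathcal G,\mathcal F$ coherent on $X\times S$. Outside a nowhere dense analytic subset of $S$, the sheaf $\mathcal Hom(\mathcal G,\mathcal F)$ and its direct image on $S$ commute with restriction to fibres.

## 2. Three local lemmas

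Let $\Omega\Subset\mathbb C^n$ be smoothly bounded and strictly pseudoconvex. Kohn's operator $Q=\bar\partial^*N$ is bounded on every Sobolev space $H^k(\Omega)$, and $\bar\partial Q+Q\bar\partial=1$ in positive antiholomorphic degree [FK]. Fix $k>n$.

**Lemma 2.1.** *There is a holomorphic map $a\mapsto u(a)\in H^k(\Omega)$, defined for small matrix-valued $(0,1)$-forms $a\in H^k(\Omega)$, such that $u(0)=1$, and $\bar\partial u+au=0$ whenever $\bar\partial a+a\wedge a=0$.*

*Proof.* Solve $u=1-Q(au)$ by a Neumann series. For integrable $a$, the form $w=\bar\partial u+au$ satisfies $w=Q\bar\partial(au)=-Q(a\wedge w)$. Hence $w=0$. ∎

Thus a smooth frame $\phi$ with $\bar\partial\phi=\phi a$, $a$ small, gives a holomorphic frame $\phi\,u(a)$.

Fix $R>1$ and a polydisc $T\subset\mathbb C^{n-2}$. Put $D=\{|x|<R\}$ and $A=\{R^{-1}<|x|<R\}$. In coordinates $(x,y,t)$ set
$$W=D\times D\times T,\qquad W_1=A\times D\times T,\qquad W_2=D\times A\times T .$$
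We call $W_1\cup W_2$ the *shell* of $W$. Let $\mathcal W$ be the Banach algebra of matrix Laurent series $\sum c_{ab}(t)x^ay^b$, with $c_{ab}$ holomorphic and norm $\sum R^{|a|+|b|}\sup_T|c_{ab}|$. Split it as $\mathcal W_1\oplus\mathcal W_0\oplus\mathcal W_2$ by the conditions
$$\mathcal W_1:\ b\ge0,\qquad \mathcal W_0:\ a<0,\ b<0,\qquad \mathcal W_2:\ a\ge0,\ b<0 .$$
Let $\pi_0$ be the projection onto the terms with $a,b<0$. We apply it coefficientwise to forms.

**Lemma 2.2.** (a) *There is an absolute $\delta>0$ such that each $G\in\mathcal W$ with $\|G-1\|<\delta$ factors as $(1+v_1)(1+v_0)(1+v_2)$. Here the $v_j\in\mathcal W_j$ have norm $<\frac12$, depend holomorphically on $G$, and vanish at $G=1$.*

(b) *Suppose $u_1(1+v_0)=u_2$ in $\mathcal W$, where $v_0\in\mathcal W_0$, $u_1$ has no negative powers of $y$, $u_2$ has no negative powers of $x$, and $\|u_1-1\|<1$. Then $v_0=0$.*

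*Proof.* For (a), apply the contraction principle to
$$v_1+v_0+v_2=G-1-(v_1v_0+v_1v_2+v_0v_2+v_1v_0v_2).$$
For (b), applying $\pi_0$ gives $v_0=-\pi_0((u_1-1)v_0)$. ∎

In the next lemma there is no variable $t$.

**Lemma 2.3.** *Let $u_1:A\times D\to GL_r$ and $u_2:D\times A\to GL_r$ be holomorphic. Suppose $g=u_1^{-1}u_2=1+v_0$, with $v_0\in\mathcal W_0$ and $\|v_0\|<1$. Write*
$$\operatorname{tr}(du_1u_1^{-1}\wedge du_2u_2^{-1})=c\,dx\wedge dy .$$
*Then there is a monic polynomial $P(x)$, with roots in $|x|\le R^{-1}$, such that $Pu_1$ and $P^{r-1}u_1^{-1}$ extend holomorphically to $D\times D$, and*
$$\frac{P'}{P}=-\frac1{4\pi i}\oint_{|y|=1}\pi_0(c)\,dy .\tag{2.1}$$

*Proof.* Let $\Pi$ be the projection onto the Hardy space of $|y|=1$, and let $\mathsf T(f)=\Pi f\Pi$. The operator $\mathsf T(f)\mathsf T(f')-\mathsf T(ff')=-\Pi f(1-\Pi)f'\Pi$ is of trace class. In terms of Fourier coefficients,
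$$\operatorname{Tr}\big(\mathsf T(f)\mathsf T(f')-\mathsf T(ff')\big)=-\sum_{l\ge1}l\operatorname{tr}(f_lf'_{-l}).\tag{2.2}$$
The operator vanishes if $f'$ has no negative modes or $f$ has no positive modes.

Put $J=u_2(x,\cdot)$ and $L(x)=\mathsf T(J^{-1})$ for $x\in D$. Then $\mathsf T(J)$ inverts $L$ modulo trace class. For $x\in A$ we have $J=u_1g$, so
$$L^{-1}=\mathsf T(u_1)\mathsf T(g).$$
Hence $L$ has index zero and is invertible outside a finite subset of $\{|x|\le R^{-1}\}$.

Near any point of $D$, add a constant finite rank operator to $\mathsf T(J)$ to get an invertible operator $M(x)$. Put $\tau=\det(ML)$. Then $\tau L^{-1}$ is holomorphic, because $\det(1+K)(1+K)^{-1}$ is entire on trace class operators $K$. Let $P$ be the monic polynomial with the same zeros and multiplicities as these local functions $\tau$. The operator $L^{-1}$ sends the constant matrix $1$ to $u_1$. So $Pu_1$ extends to $D\times D$.

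Since $g$ is invertible on the exterior bidisc, $\det u_1$ and $\det u_2$ have winding number zero. Applying $\pi_0$ to $\log\det g=\log\det u_2-\log\det u_1$ gives $\det g=1$. Thus $(\det u_1)^{\pm1}$ extend to $D\times D$. By Cramer's rule, so does $P^{r-1}u_1^{-1}$.

Write $\equiv$ for equality modulo holomorphic functions of $x$, and put $\varphi=\partial_x(J^{-1})$. We have $\tau'/\tau=\operatorname{Tr}(M^{-1}M'+L'L^{-1})$. Since $\varphi J=-J^{-1}J_x$, the family $M^{-1}M'+\mathsf T(\varphi J)$ is holomorphic with trace class values. Therefore, on $D$,
$$P'/P\equiv m:=\operatorname{Tr}\big(L'L^{-1}-\mathsf T(\varphi J)\big).$$
For $x\in A$ we have $L'L^{-1}=\mathsf T(\varphi u_1)\mathsf T(g)$. Write $\langle f\rangle=\frac1{2\pi i}\oint\operatorname{tr}f\,dy$. Then (2.2) gives
$$m=\langle\varphi u_1g_y\rangle=-\langle J^{-1}J_x\,g^{-1}g_y\rangle .$$
Now compute the two terms of $c$, using $J=u_1g$:
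$$\langle u_{1,x}u_1^{-1}J_yJ^{-1}\rangle=\langle u_1^{-1}u_{1,x}\,g_yg^{-1}\rangle=\langle J^{-1}J_x\,g^{-1}g_y\rangle=-m,$$
$$\langle u_{1,y}u_1^{-1}J_xJ^{-1}\rangle=\langle J^{-1}J_yJ^{-1}J_x\rangle-\langle g^{-1}g_yJ^{-1}J_x\rangle\equiv m .$$
In the first line we dropped a term holomorphic in $|y|<R$, and then a term which is holomorphic outside the circle and $O(y^{-3})$.

Thus $\frac1{2\pi i}\oint c\,dy\equiv-2P'/P$. Taking the negative powers of $x$ gives (2.1). ∎

The same statement holds with $(x,u_1)$ and $(y,u_2)$ interchanged, and with the same $c$.

## 3. The compactness theorem and its setting

Fix a Hermitian metric on $X$. Let $(E_i)_{i\in I}$ be reflexive sheaves of rank $r$. Give them smooth metrics on their locally free loci, with Chern connections $\nabla_i$ and curvatures $F_i$. Assume:

* **(H1)** $\sup_i\int|F_i|^2<\infty$.
* **(H2)** There is a closed set $\Sigma$ with $\mathcal H^{2n-4}(\Sigma)<\infty$ and the following property. Every point of $X\setminus\Sigma$ has a neighbourhood on which almost all $E_i$ have holomorphic frames in which the metrics converge smoothly to a metric. We call these *reference frames*.

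By Montel's theorem the transition functions of the reference frames converge. They define a bundle $E_\infty$ on $X\setminus\Sigma$. It extends as a reflexive sheaf by Fatou's lemma and (F3).

**Theorem 3.1.** *Under* (H1) *and* (H2) *there are a reduced irreducible germ $(S,0)$, an $S$-flat coherent sheaf $\mathcal F$ on $X\times S$, and points $z_i\to0$ with $\mathcal F_{z_i}\cong E_i$ for almost all $i$. The fibre $\mathcal F_0$ is torsion-free and is isomorphic to $E_\infty$ on $X\setminus\Sigma$.*

The proof occupies §§3–6.

### Lifted frames

Let $\mathscr H$ be the finite-dimensional space of $\bar\partial$-harmonic $(2,2)$-forms, and $\mathsf G$ the Green operator. By (F4),
$$\operatorname{tr}(F_i\wedge F_i)=h_i+\bar\partial\beta_i,\qquad h_i\in\mathscr H,\qquad\beta_i=\bar\partial^*\mathsf G\operatorname{tr}(F_i\wedge F_i).$$
The form $\beta_i$ is smooth wherever $E_i$ is locally free. The left side is bounded in $L^1$ and converges smoothly off $\Sigma$. So $h_i$ converges. Since the Green kernel is smooth off the diagonal, $\beta_i$ converges smoothly on compact subsets of $X\setminus\Sigma$.

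Drop the index $i$. For a local holomorphic frame $s$, let $\nabla_s$ be the flat connection making $s$ parallel, and put $D_s=\nabla_s-\nabla$. This is a $(1,0)$-form with values in $\operatorname{End}E$, and
$$\bar\partial D_s=-F,\qquad D_{sg}-D_s=-s\,(\partial g\,g^{-1})\,s^{-1}.$$

A *lifted frame* is a pair $\hat s=(s,\eta)$, where $\eta$ is a smooth $(2,0)$-form. Its *defect* is
$$\operatorname{def}\hat s=\beta+\operatorname{tr}(D_s\wedge F)-\bar\partial\eta .$$
It satisfies $\bar\partial\operatorname{def}\hat s=-h$. The *transition* between two lifted frames is
$$\hat s^{-1}\hat s'=(g,b):=\big(s^{-1}s',\ \eta'-\eta+\operatorname{tr}(D_s\wedge D_{s'})\big).$$
We also write $\hat s'=\hat s\,(g,b)$. Direct differentiation gives
$$\bar\partial b=\operatorname{def}\hat s-\operatorname{def}\hat s'.\tag{3.1}$$
For matrix $1$-forms we have $\operatorname{tr}(DD'')-\operatorname{tr}(DD')-\operatorname{tr}(D'D'')=-\operatorname{tr}((D'-D)(D''-D'))$. Hence transitions compose by the group law
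$$(g,b)(g',b')=\big(gg',\ b+b'-\operatorname{tr}(g^{-1}\partial g\wedge\partial g'\,g'^{-1})\big).\tag{3.2}$$
The inverse of $(g,b)$ is $(g^{-1},-b)$. By (3.1), two lifted frames have the same defect exactly when their transition is holomorphic.

A *primitive* on an open set is a linear map $\kappa$ from $\mathscr H$ to smooth $(2,1)$-forms with $\bar\partial\kappa(h)=-h$. Primitives exist on Stein open sets. On such a set, every holomorphic frame has a lift with defect $\kappa(h)$.

### Control

We allow an auxiliary variable $q$, near a base point of a Banach space. It is needed only in §5. Put $\lambda=(i,q)$ and $E_\lambda=E_i$. Limits and "almost all $\lambda$" refer to the product of the ultrafilter with the neighbourhood filter of the base point.

A family $(f_\lambda)$ in a Banach space is *tame* if it converges and is continuous in $q$ on some set of this filter. Given a tame family $p$, let $\mathcal C(p)$ be the class of families such that
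$$f_\lambda=\Phi(p_\lambda)\quad\text{for almost all }\lambda,$$
for some Banach-valued map $\Phi$ holomorphic near $\lim p$.

**From now on, $\mathcal C$ is either a class $\mathcal C(p)$ containing $h$, or the class of all tame families.** In both cases $\mathcal C$ is closed under forming pairs and applying holomorphic maps.

A family of smooth functions *on* an open set $V$ need only be defined near each compact subset of $V$, for almost all $\lambda$. It belongs to $\mathcal C$ if $\chi f\in C^k(X)$ does for all $k$ and all $\chi\in C_c^\infty(V)$. This condition is local. For holomorphic functions, $k=0$ suffices.

A *disc* is a closed round disc in a complex line of a coordinate chart. Cauchy's formula on parallel discs gives:

$(*)$ *A family of holomorphic functions near a disc which belongs to $\mathcal C$ near the boundary belongs to $\mathcal C$ near the disc.*

A family of lifted frames $(s,\eta)$ off $\Sigma$ is *tame* if $\eta$ is tame and the matrices of $s$ in the reference frames are tame with invertible limit. A **$\mathcal C$-structure** on an open set $V\subset X\setminus\Sigma$ is a maximal atlas of tame lifted frames whose defects and transitions belong to $\mathcal C$. Structures restrict and glue. All tame lifted frames form a structure for the tame class.

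**Lemma 3.2.** *Let $\mathcal S$ be a $\mathcal C$-structure on a Stein coordinate domain $V$. Let $e$ be a holomorphic frame of $E_\infty$ on $V$, and $\kappa$ a primitive on $V$. On any $V'\Subset V$, the structure $\mathcal S$ contains a lifted frame $(s,\eta)$ with $\lim s=e$ and defect $\kappa(h)$.*

*Proof.* Choose smooth strictly pseudoconvex domains $V'\Subset\Omega'\Subset\Omega\Subset V$. Cover $\overline\Omega$ by finitely many members $\hat s_j$ of $\mathcal S$, with a partition of unity $\chi_j$. Multiplying by fixed holomorphic matrices, we may assume $\lim s_j=e$.

Put $\phi=\sum\chi_js_j$. Then $s_j^{-1}\phi$ belongs to $\mathcal C$ and tends to $1$. So $a=\phi^{-1}\bar\partial\phi$ belongs to $\mathcal C$ and tends to $0$. By Lemma 2.1, $s=\phi\,u(a)$ is a holomorphic frame on $\Omega$, with $s_j^{-1}s\in\mathcal C$.

Write $\hat s_j\,(s_j^{-1}s,0)=(s,\eta_j)$. The differences $\eta_j-\eta_l$ belong to $\mathcal C$, so $(s,\sum\chi_j\eta_j)$ belongs to $\mathcal S$. Let $\kappa'$ be its defect. On $\Omega'$, add $Q(\kappa'-\kappa(h))$ to its second component. ∎

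**Lemma 3.3.** *Let $\mathcal S$ be a $\mathcal C$-structure near a disc $\Delta\subset X\setminus\Sigma$.*

(a) *If a family of lifted frames near $\Delta$ has defect $\kappa(h)$ and belongs to $\mathcal S$ near $\partial\Delta$, it belongs to $\mathcal S$ near $\Delta$.*

(b) *A second $\mathcal C$-structure near $\Delta$ which equals $\mathcal S$ near $\partial\Delta$ equals $\mathcal S$ near $\Delta$.*

*Proof.* On a polydisc around $\Delta$, Lemma 3.2 gives a member of $\mathcal S$ with defect $\kappa(h)$. Its transition $(g,b)$ to the given family is holomorphic. Applying $(*)$ to $g$, $g^{-1}$ and $b$ proves (a). For (b), apply (a) to a member of the second structure given by Lemma 3.2. ∎

## 4. Extending control towards the bubbling set

A *box* is a coordinate domain $W$ as in §2 whose closed shell misses $\Sigma$, together with holomorphic frames $e_j$ of $E_\infty$ near $\overline W_j$ such that $\|e_1^{-1}e_2-1\|<\delta$. It is *trivial* if $\overline W\cap\Sigma=\emptyset$ and $e_1,e_2$ come from one frame near $\overline W$.

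Every point is the centre of a box. Indeed, by (F2), choose coordinates so that $\Sigma\cap\{t=0\}$ is $\mathcal H^1$-null. Some small level set of $\max(|x|,|y|)$ in this plane then misses $\Sigma$. Rescale it to level $1$, and take $R$ near $1$ and $T$ small. Restrict the reflexive extension of $E_\infty$ to $\{t=0\}$ and take its double dual. This is free on a bidisc, so $E_\infty$ has a frame near the closed shell of the central slice. Extend it near $\overline W_1$ and $\overline W_2$ separately by Cartan's Theorem B, and shrink $T$.

Similarly, given an analytic set $Y$ of codimension $\ge2$, each point outside $\Sigma$ is the centre of arbitrarily small trivial boxes whose closed shells miss $Y$.

By (F2), a disc in the $y$-direction can be tilted to avoid $\Sigma\cup Y$. Thus:

$(**)$ *For $Y\subset W$ analytic of codimension $\ge2$, each point of $W\setminus(\Sigma\cup Y)$ lies on a disc in $W\setminus(\Sigma\cup Y)$ with boundary in the shell.*

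**Proposition 4.1.** *Let $\mathcal S$ be a $\mathcal C$-structure near the closed shell of a box $W$, and put $N=r+1$. There are $\mathcal C$-families of holomorphic functions $P_1(x,t)$ and $P_2(y,t)$, which are monic polynomials of a fixed degree $k$ in $x$ and $y$ respectively, and lifted frames $\hat\sigma_j$ on $\{P_j\ne0\}\subset W$, with these properties.*

(a) *$P_j^N\sigma_j$ and $P_j^N\sigma_j^{-1}$ extend holomorphically to $W$.*

(b) *If $(g,b)=\hat\sigma_1^{-1}\hat\sigma_2$, then $(P_1P_2)^Ng^{\pm1}$ and $(P_1P_2)^Nb$ are holomorphic on $W$ and belong to $\mathcal C$.*

(c) *Put $P_j^\infty=\lim P_j$ and $Y=\{P_1^\infty=P_2^\infty=0\}$. The $\hat\sigma_j$, on the sets $\{P_j^\infty\neq0\}\setminus\Sigma$, define a $\mathcal C$-structure on $W\setminus(\Sigma\cup Y)$. It equals $\mathcal S$ on the shell.*

(d) *If the box is trivial, then $k=0$, so $Y=\emptyset$.*

*Proof.* **Step 1: normal form.** Fix a primitive $\kappa$ near $\overline W$. Lemma 3.2 gives members $\hat s_j$ of $\mathcal S$ near $\overline W_j$, with limits $e_j$ and defect $\kappa(h)$. Factor $s_1^{-1}s_2$ by Lemma 2.2, and put
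$$\hat\sigma_1=\hat s_1\,(1+v_1,0),\qquad\hat\sigma_2=\hat s_2\,(1+v_2,0)^{-1}.$$
These belong to $\mathcal S$ on $W_1$ and $W_2$. Their transition $(g,b)$ is holomorphic, with $g=1+v_0$.

Split the Laurent series of $b$ into its three parts. Two of them are holomorphic on $W_1$ and $W_2$ respectively, and belong to $\mathcal C$. Absorbing them into the lifts, we arrange that $b=\pi_0b$.

**Step 2: the denominators.** Fix $\lambda$. The singular set of $E_\lambda$ has dimension $\le n-3$. So $E_\lambda$ is locally free near $\overline D\times\overline D\times\{t\}$ for $t$ in a dense open subset of $T$. Near such a slice choose a lifted frame $\hat e$ with defect $\kappa(h)$. We require no estimate on $\hat e$.

Write $\hat\sigma_j=\hat e\,(u_j,b_j)$. These transitions are holomorphic, so $\pi_0b_j=0$. By (3.2),
$$g=u_1^{-1}u_2,\qquad b=\pi_0\operatorname{tr}(du_1u_1^{-1}\wedge du_2u_2^{-1}).\tag{4.1}$$
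Here $d$ includes the $t$-directions. Let $b_{xy}$ be the coefficient of $dx\wedge dy$ in $b$, and expand
$$-\frac1{4\pi i}\oint b_{xy}\,dy=\sum_{l\ge0}m_l(t)\,x^{-l-1}.$$
The $m_l$ are holomorphic on all of $T$ and belong to $\mathcal C$.

By Lemma 2.3, for $t$ in our dense set, $m_l(t)$ is the $l$-th power sum of the roots of a monic polynomial. In particular $m_0$ is a nonnegative integer, independent of $t$. It converges in $\lambda$, so it equals a fixed integer $k$ for almost all $\lambda$. Newton's identities now define $P_1$ from $m_1,\dots,m_k$. **Thus $P_1$ belongs to $\mathcal C$.** Its roots lie in $|x|\le R^{-1}$.

Define $P_2$ symmetrically. It has the same degree, since $-2k$ is the coefficient of $x^{-1}y^{-1}$ in $b_{xy}$.

**Step 3: bounded poles.** By Lemma 2.3, $P_1u_1$ and $P_1^{r-1}u_1^{-1}$ have no negative powers of $x$. Hence neither do $P_1^2du_1$ and $P_1^Ndu_1u_1^{-1}$. By (4.1), the same holds for $P_1^Ng^{\pm1}$.

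It also holds for $P_1^Nb$. Indeed, discarding the nonnegative powers of $x$ from a series $f$ does not affect the negative powers of $x$ in $P_1^Nf$, and projection in $y$ commutes with multiplication by $P_1$.

These statements extend to all $t$ by continuity, and they hold symmetrically in $y$. So the expressions in (b) are polynomials in $x,y$ of bounded degree. Their coefficients are given by Cauchy integrals over $|x|=|y|=1$, so they belong to $\mathcal C$.

**Step 4: extension of the frames.** The formulas $P_1^N\sigma_1=\sigma_2(P_1^Ng^{-1})$ and $P_1^N\sigma_1^{-1}=(P_1^Ng)\sigma_2^{-1}$ extend these maps to the shell. By (F1) they extend to $W$. This proves (a) for $j=1$, and shows that $\sigma_1$ is a frame on $\{P_1\ne0\}$.

Extend its lift from $W_1$ to $W_2\cap\{P_1\ne0\}$ as $\hat\sigma_2(g,b)^{-1}$. On the Stein manifold $\{P_1\ne0\}$, the frame $\sigma_1$ has some lift with defect $\kappa(h)$. The two lifts differ by a holomorphic form. Its negative Laurent coefficients in $y$ vanish for $x\in A$, so they vanish identically. Hence our lift extends to $\{P_1\neq0\}$. The same argument applies to $\hat\sigma_2$. The relation $\hat\sigma_2=\hat\sigma_1(g,b)$ persists by the identity theorem. This proves (b).

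The family $\hat\sigma_1=\hat\sigma_2(g,b)^{-1}$ is tame on $W_2\cap\{P_1^\infty\ne0\}$. Every point of $\{P_1^\infty\ne0\}\setminus\Sigma$ lies on a slightly tilted $y$-disc within this set, with boundary in $W_2$. By Lemma 3.3(a) for the tame class, $\hat\sigma_1$ is tame on $\{P_1^\infty\ne0\}\setminus\Sigma$. The same holds for $\hat\sigma_2$. Together with (b), this gives (c).

**Step 5: trivial boxes.** By Lemma 3.2, choose a tame frame near $\overline W$ with limit $e_1=e_2$. Relative to it, $u_j\to1$ in $\mathcal W$. Lemma 2.2(b) gives $g=1$ for almost all $\lambda$. Then $u_1=u_2$ has no negative powers, so $b=0$ and $k=0$. ∎

**Corollary 4.2.** *In this situation, there is a $\mathcal C$-structure on $W\setminus\Sigma$ which equals $\mathcal S$ on the shell.*

*Proof.* Start with the structure on $W\setminus(\Sigma\cup Y)$. Around each point of $Y\setminus\Sigma$ choose a trivial box $W'\Subset W\setminus\Sigma$ whose closed shell misses $Y$. Proposition 4.1(d) gives a structure on $W'$. By $(**)$ and Lemma 3.3 it agrees with the given one on $W'\setminus Y$. Two such extensions agree on their overlap, by Lemma 3.3 applied to small discs with boundary off $Y$. ∎

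**Proposition 4.3.** *There is a compact set $K\subset X\setminus\Sigma$, depending only on $\Sigma$ and $E_\infty$, with the following property. For any $\mathcal C$, if a $\mathcal C$-structure exists near $K$, then one exists on $X\setminus\Sigma$.*

*Proof.* Choose finitely many boxes $W^\alpha$ and open sets $V^\alpha\Subset W^\alpha$ covering $X$. For $w\in X$, call $\alpha$ *relevant* if $w\in\overline{V^\alpha}$. Let $N_w$ be the intersection of the relevant boxes.

Choose a disc in $N_w$ centred at $w$, with boundary off $\Sigma$. Let $C_w\subset N_w\setminus\Sigma$ be a compact neighbourhood of its boundary. By (F2), $w$ has a neighbourhood $O_w$ such that every point of $O_w\setminus\Sigma$ lies on a disc in $N_w\setminus\Sigma$ with boundary in $C_w$. Shrink $O_w$ so that it meets only relevant $V^\alpha$. Keep finitely many $w$ for which the $O_w$ cover $X$.

For each of these $w$ and each relevant $\alpha$, use $(**)$ to choose, through each point of $C_w$, a disc in $W^\alpha\setminus\Sigma$ with boundary in the shell. Small translates of a disc serve for nearby points. So all these discs can be taken in one compact set $K\subset X\setminus\Sigma$. Enlarge $K$ to contain the closed shells.

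Let $\mathcal S$ be a structure near $K$. Corollary 4.2 gives structures $\mathcal S^\alpha$ on $W^\alpha\setminus\Sigma$. By Lemma 3.3, $\mathcal S^\alpha=\mathcal S$ near $C_w$ for relevant $\alpha$. By Lemma 3.3 again, the relevant $\mathcal S^\alpha$ agree with one another on $O_w\setminus\Sigma$. Their restrictions to the sets $V^\alpha\setminus\Sigma$ therefore glue. ∎

## 5. Reduction to finitely many parameters

**Proposition 5.1.** *There is a family $z_i\to0$ in some $\mathbb C^d$ such that $X\setminus\Sigma$ carries a $\mathcal C(z)$-structure, with no auxiliary variable.*

*Proof.* **The data.** Cover $K$ by finitely many coordinate balls $U_j\Subset U_j'\Subset U_j''\subset X\setminus\Sigma$. Choose primitives $\kappa_j$ on $U_j''$. By Lemma 3.2, choose tame lifted frames $\hat s_j(i)$ on $U_j'$ with defects $\kappa_j(h_i)$.

For an open set $V$, let $G(V)$ be the group of pairs $(g,b)$ where $g$ is a $C^1$ matrix function with $g,g^{-1},dg$ bounded, and $b$ is a bounded continuous $(2,0)$-form. The law is (3.2). This group is open in a Banach space, and its operations are holomorphic.

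Let $\Gamma\subset\prod_jG(U_j)$ be the subgroup of holomorphic pairs. It is open in a Banach space $\mathbb L$. The set $\mathscr H\times\prod_{j,l}G(U_j\cap U_l)$ is open in a Banach space $\mathbb E$. The group $\Gamma$ acts holomorphically on it by
$$(h,\gamma_{jl})\cdot q=(h,\ q_j^{-1}\gamma_{jl}\,q_l).$$
The points $p_i=(h_i,\ \hat s_j(i)^{-1}\hat s_l(i))$ converge in this open set.

**A compact map.** Take $q\in\Gamma$ as the auxiliary variable, with base point $1$. Put $p(i,q)=p_i\cdot q$. The lifted frames $\hat s_j(i)q_j$ form a $\mathcal C(p)$-structure on $\bigcup U_j$. Indeed, their transitions are components of $p$. By (3.1) these are holomorphic up to fixed smooth forms linear in $h$, so they belong to $\mathcal C(p)$ in every $C^k$.

Proposition 4.3 and Lemma 3.2 give tame lifted frames $\hat s_j'(i,q)$ on the *larger* balls $U_j'$, with defects $\kappa_j(h)$ and transitions in $\mathcal C(p)$. Write
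$$\hat s_j'(i,q)=\hat s_j(i)\,\Theta_j(i,q).$$
The $\Theta_j$ are tame holomorphic pairs. Multiplying $\hat s_j'$ by $(\lim\Theta_j)^{-1}$, we may assume $\Theta_j\to1$.

Restriction from $C^2(X)$ to bounded $C^1$ functions on an open set is compact. Consequently there are a set $I'$ in the ultrafilter and a closed ball $B\subset\Gamma$ centred at $1$ such that, on $I'\times B$:

* $\Theta=(\Theta_j|_{U_j})$ is continuous in $q$ and takes values in one compact set $Z\subset\Gamma$;
* we have
$$p_i\cdot\Theta(i,q)=\Psi(p_i\cdot q),\tag{5.1}$$
where $\Psi$ is a holomorphic map followed by a compact linear map to $\mathbb E$;
* the points $p_i\cdot q$ lie in a closed ball inside the domain of $\Psi$.

**Choice of gauge.** Using a finite net and a partition of unity, approximate the inclusion $Z\subset\Gamma$ by a continuous map $\rho:Z\to\Gamma\cap\mathbb L_0$, where $\mathbb L_0\subset\mathbb L$ is a finite-dimensional subspace. If the approximation is close enough, then $\theta\,\rho(\theta)^{-1}\in B$ for all $\theta\in Z$.

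For each $i\in I'$, the map
$$q\longmapsto\Theta(i,q)\,\rho(\Theta(i,q))^{-1}$$
sends $B$ continuously into a compact subset of $B$ independent of $i$. By Schauder's theorem it has a fixed point $q_i$.

Put $v_i=\rho(\Theta(i,q_i))\in\mathbb L_0$ and $\tilde p_i=p_i\cdot q_i$. By compactness, $q_i$ and $v_i$ converge in $\Gamma$ along the ultrafilter. So $\tilde p_i$ converges in the domain of $\Psi$. Since $\Theta(i,q_i)=q_iv_i$, equation (5.1) becomes
$$\tilde p_i-\Psi(\tilde p_i)\cdot v_i^{-1}=0 .$$

The derivative of this equation in $\tilde p$ is the identity minus a compact operator. The variable $v$ is finite-dimensional. Project the equation onto the closed range of that derivative and apply the implicit function theorem. The solutions near the limit then lie in a finite-dimensional complex submanifold. Hence $\tilde p\in\mathcal C(z)$ for some family $z_i\to0$ in $\mathbb C^d$.

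As above, the tame lifted frames $\hat s_j(i)\,q_{i,j}$ form a $\mathcal C(z)$-structure near $K$. Apply Proposition 4.3 once more. ∎

## 6. Construction of the flat family

Call a bounded family $z_i\in\mathbb C^d$ a *parameter*, and translate it to have limit $0$. The germs $f\in\mathcal O_{\mathbb C^d,0}$ with $f(z_i)=0$ for almost all $i$ form a prime ideal. Let $S=S(z)$ be the reduced irreducible germ it defines. Almost all $z_i$ lie in $S$, and almost all avoid any given proper analytic subgerm.

Put $\mathcal A=\mathcal O_{X\times S}|_{X\times\{0\}}$. Evaluation $f\mapsto(f(\cdot,z_i))_i$ identifies $\mathcal A$ with the sheaf of $\mathcal C(z)$-families of holomorphic functions. Surjectivity follows by applying Cauchy's formula on a polydisc to the map $\Phi$ representing a family. Injectivity follows by taking Taylor coefficients in the $X$-variables.

**Proposition 6.1.** *For $z$ as in Proposition 5.1, there is a coherent sheaf $\mathcal G$ on $X\times S$ with $(\mathcal G_{z_i})^{**}\cong E_i$ for almost all $i$. It is locally free along $(X\setminus\Sigma)\times\{0\}$, with restriction $E_\infty$ there.*

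*Proof.* Let $\mathcal S$ be the $\mathcal C(z)$-structure on $X\setminus\Sigma$. Define an $\mathcal A$-module $\mathcal M$ on all of $X$ as follows. A germ of $\mathcal M$ is a family of sections of $E_i$, defined on a fixed neighbourhood for almost all $i$, whose coordinates in the frames of $\mathcal S$ belong to $\mathcal C(z)$ off $\Sigma$. Off $\Sigma$ this module is locally free, with central fibre $E_\infty$.

Apply Proposition 4.1 to $\mathcal S$ in a box. By $(**)$ and Lemma 3.3, the $\hat\sigma_j$ belong to $\mathcal S$ on $\{P_j^\infty\ne0\}\setminus\Sigma$. For a germ $m$ of $\mathcal M$, put $w_j=P_j^N\sigma_j^{-1}m$. This is holomorphic, and belongs to $\mathcal C(z)$ off $\Sigma\cup\{P_j^\infty=0\}$. By (F2) and $(*)$, $w_j\in\mathcal A^r$. Moreover
$$P_2^{2N}w_1=\big((P_1P_2)^Ng\big)\,w_2 .\tag{6.1}$$

Conversely, a solution of (6.1) over $\mathcal A$ defines sections $P_j^{-N}\sigma_jw_j$ which agree where both are defined. They extend across $\{P_1=P_2=0\}$ by reflexivity, and give a germ of $\mathcal M$ by $(*)$.

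Thus $\mathcal M$ is locally the kernel of a map $\mathcal A^{2r}\to\mathcal A^r$, and so is coherent. Since $X$ is compact, it extends to a coherent sheaf $\mathcal G$ on $X\times S$ after shrinking $S$.

Evaluation gives a homomorphism $\mathcal G_{z_i}\to E_i$ for almost all $i$. Indeed, on a finite cover only finitely many generators, relations and overlap identities need to be checked. By $(*)$ the columns of $P_j^N\sigma_j$ belong to $\mathcal M$. So this homomorphism is surjective outside codimension $2$. Both sheaves have rank $r$, so it induces an isomorphism of double duals. ∎

Adjoining further parameters to $z$ gives a map $S(z,z')\to S(z)$. Pulling back a sheaf along this map preserves its fibres over $0$ and over almost all $z_i$.

**Lemma 6.2.** *Let $\mathcal G$ be coherent on $X\times S(z)$. After adjoining finitely many parameters and pulling back $\mathcal G$, its dual $\mathcal G^*$ is flat over $S$, has torsion-free central fibre, and satisfies $(\mathcal G^*)_{z_i}=(\mathcal G_{z_i})^*$ for almost all $i$.*

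*Proof.* The last assertion always holds, by (F6). Cover $X$ by finitely many compact sets near which $\mathcal G$ has a finite presentation. There $\mathcal G^*$ is the kernel $\mathcal N\subset\mathcal A^a$ of a matrix. Let $\mathcal N(0)\subset\mathcal O_X^a$ be its image in the central fibre.

As parameters are adjoined and the kernel is recomputed, the $\mathcal N(0)$ form a directed increasing family of coherent subsheaves. Such a family is stationary on compact sets. So we may assume that no further parameter enlarges $\mathcal N(0)$ on these sets.

At a point, write the stalk of $\mathcal A$ as $\mathcal O_{S,0}\{x\}$. Hironaka's criterion ([H2, §6, Prop. 10], [BM, Thm. 7.9]) says that $\mathcal A^a/\mathcal N$ is $\mathcal O_{S,0}$-flat unless some nonzero $f\in\mathcal N$ has all its monomials outside the diagram of initial exponents of $\mathcal N(0)$.

Suppose such an $f$ exists. Choose Taylor coefficients $c_1,\dots,c_m$ of $f$ which generate the ideal of all its coefficients. Then $f=\sum c_lf_l$ with $f_l\in\mathcal A^a$. After renumbering, $|c_1(z_i)|=\max_l|c_l(z_i)|>0$ for almost all $i$. Adjoin the parameters $c_l(z_i)/c_1(z_i)$.

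Now $f=c_1f'$, and one coefficient of $f'$ is $1$. The new base ring is a domain, so $f'$ lies in the new kernel and has the same monomials as $f$. Thus $f'(0)$ is a nonzero element of $\mathcal N(0)$ with no monomial in the diagram. This is absurd.

So $\mathcal A^a/\mathcal N$ is flat. Hence $\mathcal N$ is flat, and its central fibre embeds in $\mathcal O_X^a$. Flatness is open, so it holds on $X\times S$ after shrinking $S$. ∎

Applying Lemma 6.2 twice to the sheaf of Proposition 6.1 proves **Theorem 3.1**. ∎

The lemma and the ultrafilter criterion also show that the duals of a bounded set form a bounded set.

## 7. Hermitian–Einstein metrics

To verify (H2), we need $\varepsilon$-regularity for sheaves whose singular sets are not controlled in advance. We include a proof.

**Lemma 7.1.** *For Kähler metrics in a $C^\infty$-compact family, there are $\varepsilon_0,\rho_0,C_0>0$ with the following property. Let $E$ be reflexive with a Hermitian–Einstein metric. If $\rho\le\rho_0$ and $\rho^{4-2n}\int_{B_\rho}|F|^2\le\varepsilon_0$, then $E$ is locally free on $B_{\rho/2}$ and $|F|\le C_0\rho^{-2}$ on $B_{\rho/8}$.*

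*Proof.* For smooth Yang–Mills connections with small scaled energy, the Uhlenbeck–Nakajima estimate [Na] gives
$$\sup_{B_{\rho/4}}\rho^4|F|^2\le C\rho^{4-2n}\int_{B_\rho}|F|^2 .\tag{7.1}$$
So it suffices to prove local freeness, and we may assume $n\ge3$. A conformal change using a local Kähler potential replaces $F$ by its primitive part. Thus we may assume $\Lambda F=0$.

The connection is stationary, by the argument of [Ti]. Put $\Omega=\omega^{n-2}/(n-2)!$. For every Hermitian structure, $|F|^2dV\ge\operatorname{tr}(F\wedge F)\wedge\Omega$ pointwise, with equality for the given one. Pull back the Hermitian structure by the flow of a compactly supported vector field $v$. The two sides then have the same first variation, namely $\operatorname{tr}(F\wedge F)\wedge d\iota_v\Omega$. Its integral is zero by (F4). Price's monotonicity formula [Pr] follows from this identity. So the scaled energy of every small ball centred in $B_{\rho/2}$ is at most $C\varepsilon_0$.

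Suppose no $\varepsilon_0$ works, and take counterexamples with scaled energy tending to $0$. In each, choose a smooth point of the singular set in $B_{\rho/2}$. Choose holomorphic coordinates $(x,y,t)$ centred and orthonormal there, in which the singular set lies in $L=\{x=y=t_1=0\}$. Dilate enough that the Kähler metrics converge smoothly to the Euclidean metric on $\mathbb C^n$.

By monotonicity and (7.1), the curvatures tend to $0$ locally uniformly off $L$. The set $\mathbb C^n\setminus L$ is simply connected. By [U] and elliptic regularity, a subsequence therefore has unitary frames $\phi$, on an exhaustion of this set, whose connection forms tend smoothly to $0$.

Take $W$ as in §2, centred at $0$, and a polydisc $T_0\Subset T\setminus\{t_1=0\}$. Lemma 2.1 gives holomorphic frames $s_1,s_2,e$ near $\overline W_1$, $\overline W_2$ and $\overline D\times\overline D\times\overline T_0$. Each has the form $\phi(1+o(1))$. Lemma 2.2(a) changes $s_j$ to $\sigma_j$ with $\sigma_2=\sigma_1(1+v_0)$.

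Over $T_0$, Lemma 2.2(b) applies to $u_j=e^{-1}\sigma_j$ and gives $v_0=0$. By the identity theorem, $v_0=0$ over $T$. So $E$ is trivial on the shell, and hence on $W$ by (F1). This contradicts the choice of the origin. ∎

**Proposition 7.2.** *Consider rank $r$ reflexive sheaves with Hermitian–Einstein metrics of bounded energy, for Kähler metrics in a compact family. Along any ultrafilter they satisfy* (H1) *and* (H2). *In particular they form a bounded set.*

*Proof.* The energy measures converge weakly to a finite measure $\nu$. For a small $\varepsilon>0$ put
$$\Sigma=\{w:\ \nu(\overline B_\rho(w))\ge\varepsilon\rho^{2n-4}\text{ for all }0<\rho\le\rho_0\},$$
using a fixed background metric. This set is closed, and has finite $\mathcal H^{2n-4}$-measure by Vitali's covering lemma.

Near any other point, Lemma 7.1 shows that almost all $E_i$ are locally free with uniformly bounded curvature. Coulomb gauges [U] and elliptic regularity give unitary frames in which the connections converge smoothly. Apply Lemma 2.1 relative to a holomorphic frame of the limit. With interior elliptic regularity, this gives reference frames. Boundedness follows from Theorem 3.1. ∎

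**Proof of Theorem B.** Apply Proposition 7.2 and Theorem 3.1. By (F1) and (F2), the isomorphism off $\Sigma$ extends to $\mathcal F_0^{**}\cong E_\infty$. The limit metric is Hermitian–Einstein, so $E_\infty$ is polystable by (F3). Hence $\mathcal F_0$ is semistable. ∎

**Remark 7.3.** On any compact Hermitian manifold, (7.1) holds for smooth Hermitian–Einstein connections with $\Lambda F=0$ [CW, §2.2]. The same proof shows that such bundles, of fixed rank and bounded energy, form a bounded set and have torsion-free flat limits. This includes instantons of fixed topological type on class VII surfaces.

## 8. Proofs of Theorems A and C

For a torsion-free sheaf $B'$, let $Z(B')$ be the codimension $2$ cycle of $B'^{**}/B'$. Then $\mathrm{ch}_2(B')=\mathrm{ch}_2(B'^{**})-[Z(B')]$.

**Lemma 8.1.** *Let $X$ be Kähler. Consider exact sequences $0\to A\to E\to B'\to0$, with $A,E$ reflexive and $B'$ torsion-free. Suppose $A$ and $B=B'^{**}$ range in bounded sets, and $Z(B')$ has bounded volume. Then $E$ ranges in a bounded set.*

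*Proof.* Let $\mathcal I$ be the reduced ideal of the support of $Z(B')$. Volumes of subvarieties are bounded below, so the multiplicities of $Z(B')$ are at most a fixed integer $m$. Therefore $\mathcal I^mB\subset B'$ outside an analytic set $Y$ of codimension $\ge3$.

Let $a=\operatorname{rk}A$ and $\mathcal J=\operatorname{Fitt}_a(A)$. This ideal vanishes only on the singular set of $A$. Locally it is generated by minors $f$ of a presentation of $A$. By Cramer's rule, $fA$ lies in a submodule generated by $a$ elements. For $f\ne0$ this submodule has rank $a$, so it is free. Thus multiplication by $f$ on $A$ factors through a free sheaf.

We claim that $B'':=\mathcal J\mathcal I^mB$ lies in $B'$. Let $v$ be a section of $\mathcal I^mB$ on a small polydisc $V$. The obstruction to lifting it to $E$ over $V\setminus Y$ lies in $H^1(V\setminus Y,A)$. Scheja's theorem [Sc] gives $H^1(V\setminus Y,\mathcal O)=0$, so $f$ kills this obstruction. Hence $fv$ lifts to $E$ over $V\setminus Y$. The lift extends to $V$ by reflexivity. This proves the claim.

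Fitting subschemes commute with base change. So by (F5) the sheaves $\mathcal J$, $\mathcal I$ and $B''$ range in bounded sets. The preimage $E''\subset E$ of $B''$ is an extension of $B''$ by $A$, so it also ranges in a bounded set. Finally $E=E''^{**}$, and duals preserve boundedness. ∎

**Proof of Theorem A.** The set $\mathcal K$ lies in the convex hull of finitely many Kähler classes. So its classes are represented by a compact family of Kähler metrics.

(1) Refine the Harder–Narasimhan filtration to $0=E_0\subset\dots\subset E_l=E$, with stable torsion-free quotients $B_j'$. The $E_j$ are reflexive and $l\le r$. The slopes of the $B_j'$ are at most $C$, and their degrees sum to at least $-C$. So all these slopes are bounded.

Put $B_j=B_j'^{**}$. Then
$$\sum_j\big(-\mathrm{ch}_2(B_j)\,\omega^{n-2}+[Z(B_j')]\,\omega^{n-2}\big)=-\mathrm{ch}_2(E)\,\omega^{n-2}\le C .$$
By (1.1), each $-\mathrm{ch}_2(B_j)\,\omega^{n-2}$ is bounded below. Hence these numbers and the volumes of the $Z(B_j')$ are bounded above. By (1.1) again, the $B_j$ have Hermitian–Einstein metrics of bounded energy. They form a bounded set by Proposition 7.2. Now apply Lemma 8.1 inductively to the $E_j$.

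(2) The double duals satisfy the hypotheses of (1), with a new constant. So they are bounded and have finitely many Chern characters. By (F5) the quotients $E^{**}/E$ are bounded, and hence so are the kernels $E$. ∎

**Proof of Theorem C.** Fix an ultrafilter on a family $(E_i)$ of stable sheaves with the given Chern character. By Theorem A, $E_i\cong\mathcal G_{z_i}$ for some coherent family $\mathcal G$ and parameter $z$.

The $E_i^{**}$ are stable and have bounded energy by (1.1). As in Theorem B, they are fibres of a flat family $\mathcal F$ with $\mathcal F_0$ torsion-free and semistable. Joining the parameters, we may assume both families live over one germ $S(z)$.

By (F6), finitely many homomorphisms $\varphi_l:\mathcal G\to\mathcal F$ span $\operatorname{Hom}(E_i,E_i^{**})$ for almost all $i$. A nonzero multiple of the inclusion has the form $\sum_lc_{i,l}\varphi_l(z_i)$ with $|c_i|=1$. Adjoin the parameter $c$. The cokernel $\mathcal Q$ of $\sum c_l\varphi_l$ then has fibres $E_i^{**}/E_i$.

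By Hironaka's flattening theorem [H1], after a proper modification $S'\to S$, the pullback of $\mathcal Q$ has a flat quotient $\mathcal Q'$ which agrees with it over a dense Zariski open set. Almost all $z_i$ lift to this open set. By properness the lifts converge to a point $z'$ over $0$.

The kernel of $\mathcal F_{S'}\to\mathcal Q'$ is flat and has fibres $E_i$. Its fibre at $z'$ is a subsheaf of $\mathcal F_0$ with the same rank and first Chern class. It is therefore torsion-free and semistable.

If semistability implies stability, we have shown that every ultrafilter converges in the moduli space of stable sheaves, viewed inside the moduli space of simple sheaves [KO]. This space is Hausdorff for the usual reason: a nonzero map between two of its sheaves is an isomorphism. So it is compact. ∎

## References

* [Ba] D. Barlet, *Espace analytique réduit des cycles analytiques complexes compacts d'un espace analytique complexe de dimension finie*, Lecture Notes in Math. 482 (1975).
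* [BM] E. Bierstone, P. Milman, *The local geometry of analytic mappings*, ETS, Pisa, 1988.
* [BS] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.
* [CW] X. Chen, R. Wentworth, *Compactness for Ω-Yang–Mills connections*, arXiv:2106.09131.
* [Do] S. Donaldson, *Instantons and geometric invariant theory*, Comm. Math. Phys. 93 (1984).
* [Dou] A. Douady, *Le problème des modules pour les sous-espaces analytiques compacts d'un espace analytique donné*, Ann. Inst. Fourier 16 (1966).
* [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
* [FK] G. Folland, J. Kohn, *The Neumann Problem for the Cauchy–Riemann Complex*, Princeton, 1972.
* [GRT] M. Garcia-Fernandez, R. Rubio, C. Tipler, *Holomorphic string algebroids*, Trans. AMS 373 (2020).
* [GSTW] D. Greb, B. Sibley, M. Toma, R. Wentworth, *Complex algebraic compactifications of the moduli space of Hermitian Yang–Mills connections on a projective manifold*, Geom. Topol. 25 (2021).
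* [GT] D. Greb, M. Toma, *Moduli spaces of sheaves that are semistable with respect to a Kähler polarisation*, J. Éc. polytech. Math. 7 (2020).
* [H1] H. Hironaka, *Flattening theorem in complex-analytic geometry*, Amer. J. Math. 97 (1975).
* [H2] H. Hironaka, *Stratification and flatness*, in Real and Complex Singularities (Oslo, 1976).
* [KO] S. Kosarew, C. Okonek, *Global moduli spaces and simple holomorphic bundles*, Publ. RIMS 25 (1989).
* [Li] J. Li, *Algebraic geometric interpretation of Donaldson's polynomial invariants*, J. Differential Geom. 37 (1993).
* [Mal] B. Malgrange, *Sur les déformations isomonodromiques I*, Progr. Math. 37 (1983).
* [Mar] M. Maruyama, *On boundedness of families of torsion free sheaves*, J. Math. Kyoto Univ. 21 (1981).
* [Na] H. Nakajima, *Compactness of the moduli space of Yang–Mills connections in higher dimensions*, J. Math. Soc. Japan 40 (1988).
* [Pr] P. Price, *A monotonicity formula for Yang–Mills fields*, Manuscripta Math. 43 (1983).
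* [Sc] G. Scheja, *Riemannsche Hebbarkeitssätze für Cohomologieklassen*, Math. Ann. 144 (1961).
* [Sh] B. Shiffman, *On the removal of singularities of analytic sets*, Michigan Math. J. 15 (1968).
* [T1] M. Toma, *Bounded sets of sheaves on Kähler manifolds*, J. Reine Angew. Math. 710 (2016); arXiv:1103.5835.
* [T2] M. Toma, *Bounded sets of sheaves on relative analytic spaces*, arXiv:1906.05853.
* [Te] A. Teleman, *Holomorphic bundles framed along a real hypersurface and the Riemann–Hilbert problem*, arXiv:2310.04341.
* [Ti] G. Tian, *Gauge theory and calibrated geometry, I*, Ann. of Math. 151 (2000).
* [U] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).
* [W] H. Widom, *Asymptotic behavior of block Toeplitz matrices and determinants*, Adv. Math. 13 (1974).
* [Z] K. Zhou, *Algebraic limits of Hermitian–Yang–Mills connections on Kähler surfaces*, arXiv:2610.01221.
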